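# Ricci-flat ALE metrics and symplectic fillings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bando, Kasue and Nakajima conjectured that simply connected Ricci-flat ALE 4-manifolds are hyperkähler. We prove this when the underlying manifold is a symplectic filling of any contact structure. No relation between the metric and the symplectic form is assumed. In particular, every complete Ricci-flat metric of Euclidean volume growth on a smooth affine surface is Kähler for some complex structure. We also show that the ALE spaces bubbling off Einstein metrics on a 4-manifold with $b_2^+>1$ and non-zero Seiberg–Witten invariant are negative definite. They are anti-self-dual when the limit is a Kähler–Einstein orbifold of negative scalar curvature. The general conjecture remains open.

**AMS Classification.** 53C25; 53D35, 57R57

**Keywords.** ALE spaces, Einstein metrics, symplectic fillings, tight contact structures, Seiberg–Witten equations

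## 1 Introduction

### 1.1 Facts and questions on Ricci-flat ALE spaces

All manifolds in this paper are oriented. A complete Riemannian 4-manifold is *asymptotically locally Euclidean* (ALE) if it has one end, and this end is asymptotic to $\mathbb R^4/\Gamma$ for a finite group $\Gamma\subset SO(4)$ acting freely on $S^3$. A complete Ricci-flat 4-manifold is ALE exactly when it has Euclidean volume growth [BKN, CN].

Kronheimer classified the hyperkähler examples [Kr]. By work of Wright [Wr] and Şuvaina [Su], every Ricci-flat ALE manifold with $W^+=0$ is Kähler. The underlying manifolds are precisely the Milnor fibres of the $\mathbb Q$-Gorenstein smoothings of the *T-singularities*. These are the smooth point, the rational double points, and the cyclic quotients $\frac1{dn^2}(1,dna-1)$ with $\gcd(a,n)=1$.

**Conjecture 1.1** ([BKN]). *A simply connected Ricci-flat ALE 4-manifold is hyperkähler for one of its orientations.*

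Nakajima [Na] proved this when $\Gamma\subset SU(2)$ and the manifold has a spin structure extending the standard one at infinity. Lock and Viaclovsky [LV] proved it for manifolds diffeomorphic to a resolution of $\mathbb C^2/\Gamma$, using the ALE version of the Hitchin–Thorpe inequality.

One reason for interest in the conjecture is that Ricci-flat ALE spaces are the *bubbles* which appear when Einstein metrics on a closed 4-manifold converge to an orbifold [An, BKN, Ba]. LeBrun and Ozuch [LO] showed that a sequence with positive Einstein constant and singular Hermitian limit is eventually Kähler, provided that its bubbles are anti-self-dual. This leads to a second problem.

**Question 1.2.** *Which bubbles can occur on a given smooth 4-manifold? When must they be anti-self-dual?*

### 1.2 Statement of results

By a *symplectic filling* we mean a compact connected symplectic 4-manifold whose non-empty boundary carries a positive contact structure on which the symplectic form is positive. Such fillings are often called weak.

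**Theorem 1.3.** *Let $X$ be a symplectic filling. Every complete Ricci-flat metric of Euclidean volume growth on the interior of $X$ is anti-self-dual and Kähler.*

The proof works under the weaker assumption that the Kronheimer–Mrowka invariant $\mathrm{SW}_{(X,\xi)}$ of [KM] is not identically zero for some contact structure $\xi$ on $\partial X$. There is no assumption on the group at infinity, on spin structures, or on which contact structure is filled.

**Corollary 1.4.** *Let $S$ be a smooth affine surface, the interior of a Stein domain, a resolution of a small Stein neighbourhood of a normal surface singularity, or a blow-up of one of these. Then $S$ carries a complete Ricci-flat metric of Euclidean volume growth if and only if it is diffeomorphic to the open Milnor fibre of a $\mathbb Q$-Gorenstein smoothing of a T-singularity. If $S$ is simply connected, every such metric is hyperkähler.*

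*Proof.* In each case $S$ is diffeomorphic to the interior of a compact Kähler surface with strictly pseudoconvex boundary, and this is a symplectic filling. Apply Theorem 1.3 and the classification recalled above. ∎

The case of resolutions is the theorem of [LV]. We now turn to Question 1.2. The *link* of an orbifold point is oriented as the boundary of a neighbourhood of the point. For a spherical space form $Y=S^3/\Gamma$ put
$$\delta(Y)=3\eta(Y)-\frac2{|\Gamma|},$$
where $\eta$ is the signature eta invariant of the round metric [APS].

**Theorem 1.5.** *Let $M$ be a closed 4-manifold with $b_2^+(M)>1$ and non-zero Seiberg–Witten invariant. Let $g_i$ be Einstein metrics on $M$, with a fixed Einstein constant, converging in the Gromov–Hausdorff sense to a compact 4-dimensional orbifold $N$.*

1. *Every bubble has $b_2^+=0$. The link $Y$ of each singular point bounds a negative definite region $X\subset M$ with $4b_1(X)+b_2(X)\le 2+\delta(Y)$.*
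2. *If $N$ has negative scalar curvature and is Kähler for its given orientation, then every bubble is anti-self-dual.*
3. *If, in addition, $H^0(N,\Omega^1_N\otimes K_N)=0$ in the orbifold sense, then $g_i$ is locally Kähler for all large $i$.*

The space in (3) is Serre dual to the obstruction space $H^2(N,T_N)$.

**Corollary 1.6.** *In the situation of Theorem 1.5, no singular point of $N$ is a rational double point with reversed orientation, except possibly $A_1$ and $A_3$.*

*Proof.* Let $L=S^3/\Gamma$ be the link of a rational double point with $k$ exceptional curves. Lemma 2.2 below gives $\delta(L)=k-2$, so
$$2+\delta(-L)=4-k-\frac4{|\Gamma|}.$$
This is negative for $k\ge4$. For $k=2$ it equals $2/3$, so $X$ would be a rational homology ball. That is impossible, because $|H_1(L)|=3$ is not a square. ∎

**Remark 1.7.** These results fall short of Conjecture 1.1, since they say nothing about indefinite ALE spaces. Also, an embedding in a closed symplectic manifold cannot replace the hypothesis of Theorem 1.3. The free $\mathbb Z/2$ quotient of the Eguchi–Hanson space, with reversed orientation, embeds in $\overline{\mathbb{CP}}{}^2$ and hence in every blow-up, but it is not anti-self-dual.

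Section 2 collects the index formulas, the results from contact topology and the lattice computations that we need. In Section 3 we prove a lower bound for the homotopy invariant of every tight contact structure on a spherical space form. Combined with Lisca's vanishing theorem [Li], this shows that every filling satisfies the reverse of the Hitchin–Thorpe inequality, which gives Theorem 1.3. We then prove Theorem 1.5.

## 2 Preliminaries

Let $X$ be a compact 4-manifold with boundary $Y=S^3/\Gamma$, and set
$$V(X)=2\chi(X)+3\sigma(X)+\delta(Y).$$
Consider a metric on the interior of $X$ that is either Ricci-flat ALE with group $\Gamma$, or isometric to $\mathbb R^4/\Gamma$ outside a compact set. The Gauss–Bonnet and signature theorems give (see [Na, LV])
$$V(X)=\frac1{4\pi^2}\int\Big(2|W^+|^2+\frac{s^2}{24}-\frac{|\mathrm{Ric}_0|^2}{2}\Big).\tag{2.1}$$
The integrand is the Chern–Weil form of $p_1(\Lambda^+)$.

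The formula extends to orbifolds with isolated singular points. One removes a neighbourhood of each singular point before computing $\chi$ and $\sigma$, and subtracts $\delta$ of its link. Since $\eta$ changes sign with the orientation,
$$\delta(Y)+\delta(-Y)=-\frac4{|\Gamma|}.\tag{2.2}$$

Let $\xi$ be an oriented plane field on a rational homology sphere. Gompf's invariant [Go] is
$$\theta(\xi)=c_1^2(X)-2\chi(X)-3\sigma(X),$$
where $X$ is any almost complex manifold having $\xi$ as the complex tangencies of its boundary. We use the following results.

**Theorem 2.1.** *Let $X$ be a compact connected 4-manifold with a contact structure $\xi$ on its boundary.*

1. *If $X$ is a symplectic filling of $\xi$, then $\mathrm{SW}_{(X,\xi)}\not\equiv0$* [KM].
2. *If $\mathrm{SW}_{(X,\xi)}\not\equiv0$, then $\xi$ is induced by an almost complex structure on $X$* [KM], *and $\xi$ is tight* [MR].
3. *If $\mathrm{SW}_{(X,\xi)}\not\equiv0$ and $\partial X$ has a metric of positive scalar curvature, then $b_2^+(X)=0$* [Li, Theorem 3.2].

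For symplectic fillings, (3) was also proved by Ohta and Ono [OO].

A finite subgroup of $SO(4)$ acting freely on $S^3$ is conjugate in $O(4)$ to a subgroup of $U(2)$. Thus every spherical space form is $L$ or $-L$, where $L$ is the link of $\mathbb C^2/\Gamma$ for some $\Gamma\subset U(2)$. If $\Gamma$ is cyclic, then $-L$ is again such a link. We write $\xi_{\rm st}$ for the complex tangencies of $L$.

**Lemma 2.2.** $\delta(L)=\theta(\xi_{\rm st})$.

*Proof.* Give the minimal resolution $X$ of $\mathbb C^2/\Gamma$ a Hermitian metric equal to the flat metric outside a compact set. Then $\Lambda^+=\mathbb R\oplus K_X$, and the Levi-Civita connection preserves this splitting on the end. Change the connection on a compact set so that it preserves the splitting everywhere. The Chern–Weil integral (2.1) is unchanged, and it now equals $c_1^2(X)$. ∎

Next consider a connected negative definite plumbing tree with vertices $v_i$. Write $v_i^2=-a_i$, and let adjacent vertices have product $1$. Let $K$ be the rational class with $K\cdot v_i=a_i-2$ for all $i$.

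**Lemma 2.3.**

1. *If $x$ and $k$ are rational classes with $|x\cdot v_i|\le k\cdot v_i$ for all $i$, then $x^2\ge k^2$.*
2. *Suppose the tree is the chain of the negative continued fraction $p/q=[a_1,\dots,a_n]$. Define $w$ by $w\cdot v_1=1$ and $w\cdot v_i=0$ for $i>1$. Then*
$$w^2=-\frac qp,\qquad K\cdot w=\frac{q+1}p-1.$$

*Proof.* If $Q$ is the intersection matrix, then $-Q$ is positive definite with non-positive off-diagonal entries. Hence $-Q^{-1}$ has non-negative entries, and (1) follows.

For (2), define $d_{n+1}=0$, $d_n=1$ and $d_{i-1}=a_id_i-d_{i+1}$, so that $d_1=q$ and $d_0=p$. Then $w=-\frac1p\sum d_iv_i$, which gives $w^2$. The formula for $K\cdot w$ follows from
$$\sum(a_i-2)d_i=\sum(d_{i-1}-2d_i+d_{i+1})=p-q-1.\qquad∎$$

Suppose that $\Gamma\subset U(2)$ is not cyclic, and put $Y=-L$. The surface $\mathbb{CP}^2/\Gamma$ has three singular points on the curve at infinity. The minimal resolution $P$ of a neighbourhood of that curve is a star-shaped plumbing with boundary $Y$. Its central weight is $e_0\ge-1$, and its legs are the chains of
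$$1/r_j=p_j/q_j=[a_{j,1},\dots,a_{j,n_j}],\qquad a_{j,i}\ge2,\quad j=1,2,3.$$
In Seifert notation, $Y=M(e_0;r_1,r_2,r_3)$. Put
$$n=\sum n_j,\qquad R=e_0+\sum r_j>0,\qquad \chi_0=\sum\frac1{p_j}-1>0,$$
and let $K_j,w_j$ be the classes of Lemma 2.3 for the $j$-th leg.

**Lemma 2.4.** $\delta(Y)=\sum_jK_j^2+R+2\chi_0+n-7$.

*Proof.* Let $v'$ be the component of the central vertex of $P$ orthogonal to the legs. By Lemma 2.3 and adjunction, $v'^2=R$ and
$$K_P\cdot v'=-e_0-2-\sum K_j\cdot w_j=-R-\chi_0.$$
Also $\chi(P)=n+2$ and $\sigma(P)=1-n$.

The resolution of $\mathbb{CP}^2/\Gamma$ is closed, so it satisfies $c_1^2=2\chi+3\sigma$. By additivity and Lemma 2.2,
$$-\delta(L)=K_P^2-2\chi(P)-3\sigma(P)=\sum K_j^2+\frac{(R+\chi_0)^2}{R}+n-7.$$

The image of $\Gamma$ in $PU(2)$ has order $m=2/\chi_0$. If $z$ is the order of the kernel, then $R=z/m$. Thus $|\Gamma|=mz=4R/\chi_0^2$, and the lemma follows from (2.2). ∎

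Finally, we state the part of the classification of tight contact structures that we need.

**Theorem 2.5.** *Let $\xi$ be a tight contact structure on a spherical space form $Y$.*

1. *If $Y=L$, then $\xi$ is obtained by Legendrian surgery on a link of unknots realizing the graph of the minimal resolution.*
2. *Let $Y=-L=M(e_0;r_1,r_2,r_3)$ with $\Gamma$ non-cyclic. Then $\xi$ is obtained by contact surgery on parallel Legendrian copies of the unknot with $tb=-1$. One copy has coefficient $+1$, another $|e_0|$ copies have coefficient $-\operatorname{sign}(e_0)$, and three copies have coefficients $-1/r_j$.*

Part (1) is due to Giroux [Gi] and Honda [Ho] for lens spaces, and to Wu [Wu] and Ghiggini [Gh] otherwise. Part (2) is in [GLS] for $e_0\ge0$, and in [LS, Ma] for $e_0=-1$. In [GLS] the $e_0$ Legendrian surgeries are absorbed into a single coefficient $-1/(e_0+r_1)$. Expanding that coefficient as in [DGS] gives the description above.

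## 3 Proofs of the main results

**Proposition 3.1.** *Every tight contact structure $\xi$ on a spherical space form $Y$ satisfies $\theta(\xi)\ge\delta(Y)$.*

When $Y$ is a singularity link, this says that the standard structure minimizes $\theta$. Comparisons of that kind were used by Etnyre, Ozbagci and Tosun [EOT] to obstruct rational ball fillings.

*Proof.* Suppose first that $Y=L$. By Theorem 2.5(1), $\xi$ is induced by a Stein structure on the plumbing of the minimal resolution. Its first Chern class $c$ is given by rotation numbers, so $|c\cdot v_i|\le a_i-2$. Lemma 2.3 gives $c^2\ge K^2$. Hence $\theta(\xi)\ge\theta(\xi_{\rm st})=\delta(Y)$.

Now suppose that $Y=-L$ with $\Gamma$ non-cyclic, and use the diagram of Theorem 2.5(2). By [DGS], the contact $(-1/r_j)$-surgery can be replaced by Legendrian surgeries on knots $L_{j,1},\dots,L_{j,n_j}$. Here $L_{j,1}$ is a copy of the unknot stabilized $a_{j,1}-1$ times. For $i>1$, the knot $L_{j,i}$ is a push-off of $L_{j,i-1}$ stabilized $a_{j,i}-2$ times.

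Let $T$ be the trace of the resulting diagram, with all knots oriented in parallel. Let $c\in H^2(T)$ be given by the rotation numbers, and let $\ell$ be the number of contact $(+1)$-surgeries. By [DGS, Corollary 3.6],
$$\theta(\xi)=c^2-2\chi(T)-3\sigma(T)+4\ell.\tag{3.1}$$

Let $U\in H_2(T)$ be the class of the first $(+1)$-surgery curve, so that $U^2=0$. Let $U_1,\dots,U_{|e_0|}$ be the classes of the next $|e_0|$ copies. Over $\mathbb Q$ put
$$y_k=U_k-\tfrac12U,\qquad v_{j,1}=L_{j,1}-\tfrac12U,\qquad v_{j,i}=L_{j,i}-L_{j,i-1}\quad(i>1).$$
A Legendrian knot links its push-off $tb$ times. From this we read off the following.

- For each $j$, the $v_{j,i}$ span the chain of $p_j/q_j$, and different chains are orthogonal.
- The $y_k$ are orthogonal to each other and to the chains, and $y_k^2=-\operatorname{sign}(e_0)$.
- $U\cdot y_k=U\cdot v_{j,1}=-1$, and $U\cdot v_{j,i}=0$ for $i>1$.

The component $U'$ of $U$ orthogonal to the chains and to the $y_k$ therefore has square $e_0+\sum r_j=R>0$. It follows that
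$$\sigma(T)=1-n-e_0,\qquad\chi(T)=2+n+|e_0|.$$
We have $\ell=1$ if $e_0\ge0$ and $\ell=2$ if $e_0=-1$. In both cases (3.1) becomes
$$\theta(\xi)=c^2+n+e_0-3.$$

The class $c$ vanishes on the $y_k$. The numbers of stabilizations give
$$|c\cdot v_{j,i}|\le(K_j+w_j)\cdot v_{j,i}.$$
Since $U'^2>0$, Lemma 2.3 yields
$$c^2\ \ge\ \sum_j(K_j+w_j)^2=\sum_j\Big(K_j^2+r_j+\frac2{p_j}-2\Big).$$
Hence $\theta(\xi)\ge\sum K_j^2+R+2\chi_0+n-7$, which is $\delta(Y)$ by Lemma 2.4. ∎

**Theorem 3.2.** *Let $X$ be a compact connected 4-manifold whose boundary $Y$ is a spherical space form. If $\mathrm{SW}_{(X,\xi)}\not\equiv0$ for some contact structure $\xi$, then $V(X)\le0$.*

*Proof.* By Theorem 2.1, $\xi$ is tight, it is induced by an almost complex structure on $X$, and $X$ is negative definite. So $c_1^2(X)\le0$, and Proposition 3.1 gives
$$V(X)=c_1^2(X)+\delta(Y)-\theta(\xi)\le0.\qquad∎$$

*Proof of Theorem 1.3.* The metric is ALE, with some group $\Gamma$, so $Y=\partial X$ is connected. Let $X'\subset X$ be the region bounded by a distant cross-section $Y'=S^3/\Gamma$. The end is a product over both $Y$ and $Y'$, so the region $C$ between them is an h-cobordism. In particular $\pi_1(Y)\cong\Gamma$. By Perelman's elliptization theorem, $Y$ is a spherical space form.

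Give $C$ a metric which is a round cylinder near each boundary component. Its universal cover has signature zero and is bounded by round spheres. By the signature theorem the integral of the Pontryagin form vanishes on the cover, and hence on $C$. The signature theorem for $C$ now gives $\eta(Y)=\eta(Y')$. Therefore $V(X)=V(X')$.

By (2.1) and Theorem 3.2,
$$\frac1{2\pi^2}\int|W^+|^2=V(X')=V(X)\le0.$$
Thus $W^+=0$, and the metric is Kähler by [Wr]. ∎

For Theorem 1.5 we need a variant of the standard argument of stretching a neck of positive scalar curvature (cf [Li, Section 3]). We use the convention $\Delta=d^*d$.

**Lemma 3.3.** *Let $M$ be as in Theorem 1.5, and let $Z\subset M$ be a compact region bounded by spherical space forms. If $Z$ has a metric of positive scalar curvature which is a round cylinder near each boundary component, then $b_2^+(Z)=0$.*

*Proof.* Let $\widehat Z$ be $Z$ with cylindrical ends attached, and suppose that $b_2^+(Z)>0$. By [APS] there is a non-zero $L^2$ harmonic self-dual form $\omega$ on $\widehat Z$. We can write $\omega=\omega_c+d\gamma$, where $\omega_c$ has compact support and $\gamma$ decays exponentially.

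Fix a $\mathrm{Spin}^c$ structure on $M$ with non-zero invariant and first Chern class $c$. Choose a $C^0$-small self-dual form $\mu$, supported inside $Z$, with
$$\int\mu\wedge\omega\ne2\pi\,c\cdot[\omega_c].$$
Extend the metric over $M$ and insert necks $[0,T]\times\partial Z$. For every $T$ the equations
$$D_A\Phi=0,\qquad iF_A^+=q(\Phi)+\mu$$
have a solution.

The Weitzenböck formula bounds $|\Phi|$ independently of $T$. Since $\mu$ is small, it also gives $\Delta|\Phi|^2+\kappa^2|\Phi|^2\le0$ on $Z$ and the necks, for some fixed $\kappa>0$. By the maximum principle,
$$|\Phi|^2\le C\,\frac{\cosh\kappa t}{\cosh\kappa T}$$
there, where $t$ is the neck coordinate, extended by zero over $Z$. So $\|F_A^+\|_{L^2}$ is bounded. Then $\|F_A^-\|_{L^2}$ is bounded too, because $c^2$ is fixed.

As $T\to\infty$, a subsequence of the forms $iF_A$ converges weakly to a closed $L^2$ form $F$ on $\widehat Z$ with $F^+=\mu$. Then
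$$\int\mu\wedge\omega=\int F\wedge\omega=\int F\wedge\omega_c=2\pi\,c\cdot[\omega_c],$$
a contradiction. ∎

*Proof of Theorem 1.5.* We use the following description from [An, BKN, Ba], valid after passing to a subsequence. The metrics converge smoothly away from the singular points of $N$, and the volumes converge. To each singular point $p$ there corresponds a finite tree of bubbles, which are Ricci-flat ALE orbifolds. Remove from each bubble its end and neighbourhoods of its singular points. The remaining pieces glue together along spherical space forms to a region $X_p\subset M$, bounded by the link $Y_p$ of $p$.

Adding the orbifold versions of (2.1) over the bubbles $B$ of the tree gives
$$V(X_p)=\frac1{2\pi^2}\sum_B\int_B|W^+|^2\ \ge0.\tag{3.2}$$

**(1)** Let $B$ be a bubble. Let $h$ be the sum of the Green's functions with poles at the singular points of $B$ and the Green's potential of a positive, rapidly decreasing function. Then $\Delta h>0$ away from the poles. At infinity and at each pole, $h$ is asymptotic, with derivatives, to a positive multiple of $r^{-2}$.

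For $u=\sqrt h$ we have
$$\Delta u=\frac{\Delta h}{2u}+\frac{|dh|^2}{4u^3}>0.$$
So $u^2g_B$ has positive scalar curvature, and each of its ends is asymptotic to a round cylinder. Far out, we can make the ends exactly cylindrical while keeping the scalar curvature positive. Lemma 3.3 gives $b_2^+(B)=0$.

The pieces of $X_p$ are glued along rational homology spheres, so $X_p$ is negative definite. Since $b_3(X_p)=b_1(X_p)$, we get
$$V(X_p)=2-4b_1(X_p)-b_2(X_p)+\delta(Y_p),$$
and (3.2) gives the stated inequality.

**(2)** On a Kähler orbifold $|W^+|^2=s^2/24$. Hence (2.1) gives
$$(2\chi+3\sigma)(M)=\frac1{32\pi^2}\int_Ns^2+\sum_pV(X_p).$$
LeBrun's estimate [Le] says that every metric on $M$ satisfies
$$\frac1{32\pi^2}\int_Ms^2\ge(2\chi+3\sigma)(M).$$
Applying this to $g_i$ and passing to the limit, we find $\sum_pV(X_p)\le0$. By (3.2), every bubble is anti-self-dual.

**(3)** As in [LO], we first show that the eigenvalues of $W=W^+(g_i)$ converge uniformly. By (2) and the Gauss–Bonnet and signature formulas on $M$,
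$$\int_M|W|^2\to\int_N|W^+|^2.$$
So $|W|^2$ does not concentrate at the singular points.

The Sobolev constants of the $g_i$ are uniformly bounded, and $W$ satisfies the equation [De]
$$\nabla^*\nabla W=-\tfrac s2W+6W^2-2|W|^2\,\mathrm{Id}.\tag{3.3}$$
Moser iteration therefore bounds $|W|$ uniformly.

Differentiate (3.3). The commutator terms involve only the Ricci tensor and the curvature of $\Lambda^+$. For an Einstein metric that curvature is $W+s/12$, and it is divergence free. Hence $\nabla W$ satisfies a linear equation
$$\nabla^*\nabla(\nabla W)=Q(\nabla W)$$
with $Q$ uniformly bounded. A second Moser iteration gives
$$\varepsilon_i:=\sup|\nabla W|\le C\|\nabla W\|_{L^2}.\tag{3.4}$$
The right side is bounded by (3.3). It then tends to zero, because $W^+$ is parallel on $N$. So the eigenvalues of $W$ converge uniformly to $(s/6,-s/12,-s/12)$.

Let $\lambda$ be the lowest eigenvalue, which is simple, and let $\omega$ be a unit eigenform, defined up to sign. If $\varepsilon_i=0$, then $\omega$ is parallel and $g_i$ is locally Kähler. Suppose instead that $\varepsilon_i>0$ along a subsequence. Put
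$$E=\omega^\perp\subset\Lambda^+,\qquad b=\nabla\omega\in\Omega^1(E),\qquad\rho=(W+s/12)|_E.$$
Then $b$ and $\nabla^E\rho$ are $O(\varepsilon_i)$. Applying the curvature of $\Lambda^+$ to $\omega$ gives
$$d^Eb=c_0\,\omega\times\rho\tag{3.5}$$
for a universal constant $c_0\ne0$. Here $\rho$ is viewed as an $E$-valued 2-form whose form part lies in $E$. Testing (3.5) on a fixed ball in the regular region shows that $\rho=O(\varepsilon_i)$ on that ball, and hence everywhere.

By elliptic regularity we may assume that $\nabla W/\varepsilon_i$, $b/\varepsilon_i$ and $\rho/\varepsilon_i$ converge smoothly on the regular part of $N$ to bounded limits. Call the last two $b_\infty$ and $\rho_\infty$. The first limit is non-zero by (3.4), since small neighbourhoods of the singular points have small volume.

Pairing (3.3) with $\omega\otimes\omega$ gives
$$\Delta\lambda=3\lambda(\lambda-s/6)+O(\varepsilon_i^2).$$
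Since $\operatorname{tr}\rho=s/6-\lambda$, the Lipschitz function $u=\operatorname{tr}\rho_\infty$ satisfies $\Delta u=\frac s2u$. As $s<0$, we get $u=0$.

The $\omega$-component of the Bianchi identity for $\Lambda^+$ reads
$$d\lambda\wedge\omega+(\lambda+s/12)\,d\omega=O(|b||\rho|).$$
Dividing by $\varepsilon_i$ and passing to the limit, we see that the skew-symmetrization of $b_\infty$ vanishes. Write $b_\infty=\beta+\bar\beta$, where $\beta$ is a 1-form with values in $K_N=\Lambda^{2,0}$. The vanishing just obtained says that $\beta$ has type $(1,0)$.

The right side of (3.5) has no $(1,1)$ part, so $\bar\partial\beta=0$. Being bounded, $\beta$ extends over the orbifold points. By hypothesis $\beta=0$, and then $\rho_\infty=0$ by (3.5).

But $|\nabla W|\le C(|b|+|\nabla^E\rho|)$, so the limit of $\nabla W/\varepsilon_i$ vanishes. This contradiction completes the proof. ∎

Parts (2) and (3) use the hypothesis on $M$ only through LeBrun's estimate. By [Le] they therefore also hold for complex surfaces of general type with $b_2^+=1$.
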